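\documentclass[12pt]{article}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\ord}{\operatorname{ord}}

\title{Small denominators and the\\ Wess-Zumino-Witten energy of nef classes}
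\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract.}
S.-W. Zhang conjectured that the energy of a nef, relatively ample line bundle on a fibration is bounded from below, over $\CC$ and over any complete discretely valued field. We disprove this conjecture in every positive characteristic. For a family of ruled surfaces depending on a $p$-adic parameter, we compute the infimum of the energy, and find that it is finite exactly when the parameter satisfies a Diophantine condition. The minimizing metrics come from Harder-Narasimhan rays in subbundles of high direct images.

Over $\CC$, the same phenomenon occurs for real classes on K3 surfaces. We deduce that a nef class on a projective K3 surface need not contain a positive current with bounded potential, which disproves a conjecture of Tosatti on collapsing Ricci-flat metrics.

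\tableofcontents

\section{Introduction}

Let $F$ be $\CC$ or a complete discretely valued field. Let $\pi : X \to B$ be a flat morphism of relative dimension $n$ from a smooth projective variety to a smooth projective curve over $F$, with $X$, $B$ and the generic fiber geometrically integral. Take a relatively ample $\QQ$-line bundle $L$ with $L^{n+1} = 0$. The \textit{energy} of a pair of metrics on $L$ is
\begin{equation}\label{eq_energy}
\Psi(h_0, h) := \int_{X^{\rm an}} \log \frac{|\cdot|_h}{|\cdot|_{h_0}} \cdot \sum_{i = 0}^{n+1} c_1(L, h_0)^i \wedge c_1(L, h)^{n+1-i}.
\end{equation}
We let $h$ vary in the space $\cH^+(L)$ of relatively positive metrics. Over $\CC$, these are the smooth metrics whose curvature is positive on $\ker d\pi$. Over a discretely valued field, they are the metrics given by models of $L$ which are relatively ample over a model of $B$.

Over $\CC$, the critical points of $\Psi$ solve the Wess-Zumino-Witten equation $c_1(L,h)^{n+1} = 0$, and $\Psi$ is a nonlinear version of the Donaldson functional, cf. \cite{Don}, \cite{FLW}. Finski \cite{Fin} showed, for submersions, that this equation has approximate solutions precisely when $L$ is nef. So nefness plays the role of semistability. As the Donaldson functional of a semistable bundle is bounded from below, one is led to two questions.

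\medskip
\noindent A) Is the energy bounded from below when $L$ is nef?

\medskip
\noindent B) How can its infimum be computed?
\medskip

The expected answer to the first one was the following.

\medskip
\noindent\textbf{Conjecture 1.} (Zhang \cite[\S 2.1]{Zh}) If $L$ is nef, then $\inf_{h \in \cH^+(L)} \Psi(h_0, h) > -\infty$.
\medskip

Zhang's formulation also allows $L^{n+1} \neq 0$ and polarized bases of any dimension; we have stated only the case we need. He proved the bound for \textit{almost every} embedding of a finitely generated field of definition into a local field, in characteristic zero and in characteristic $p$. Over $\CC$, he also proved it for projectivizations of semistable bundles, where the infimum is that of the Donaldson functional.

Our first result shows that the words ``almost every'' cannot be removed. For a vector bundle $E$ of rank two, we write $\PP(E)$ for the space of its quotient lines and put $L_E := \cO(1) - \frac{1}{2} \pi^* \det E$. Over a curve, $L_E^2 = 0$.

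\begin{thm}\label{thm_main}
For every prime $p$, there are powers $q, Q > 1$ of $p$, a curve $B$ over $F = \mathbb{F}_q((t))$ and vector bundles $E_a$ of rank two on $B$, indexed by $a \in \ZZ_p$, with the following properties.

a) The $\QQ$-line bundle $L_{E_a}$ is nef if and only if $a \notin \NN$.

b) For $a \notin \NN$, the energy is bounded from below on $\cH^+(L_{E_a})$ if and only if
\begin{equation}\label{eq_series}
\sum_{n = 0}^{\infty} \frac{1}{Q^n \cdot |a - n|_p} < + \infty.
\end{equation}
In particular, Conjecture 1 is false in every positive characteristic.
\end{thm}

\begin{rem}
a) For an explicit counterexample, put $n_0 = 0$, $n_{i+1} = n_i + Q^{n_i}$, and let $a \in \ZZ_p$ be the limit of the $n_i$. It has infinitely many nonzero digits, so $a \notin \NN$. Each $n = n_i$ contributes $1$ to (\ref{eq_series}). The counterexamples form a dense $G_\delta$ subset of $\ZZ_p$ of Haar measure zero.

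b) The exact value of the infimum is given in (\ref{eq_exact}).

c) Products with $\PP^e$, with a product metric on the polarization of the base, give counterexamples over bases of any dimension.
\end{rem}

The bundles $E_a$, $a \notin \NN$, are semistable, and the divergence comes from metrics which are not induced by models of $E_a$. To describe these metrics, let $B_0$ be a smooth projective geometrically integral curve over $k = \mathbb{F}_q$. Put $R = k[[t]]$ and $\cB = B_0 \times_k \operatorname{Spec} R$, and let $B$ be the generic fiber of $\cB$. We denote by $\Fr$ the absolute $q$-Frobenius. For a bundle $E$ of rank two on $B$, the pull-back $\Fr^{j*} E$ is a subbundle of the direct image $\pi_* \cO(q^j)$. Any extension $\cG$ of $\Fr^{j*} E$ to a vector bundle on $\cB$ therefore induces a Fubini-Study metric $FS_j(\cG) \in \cH^+(L_E)$, see Section \ref{sect_deq}.

If $\cG|_{B_0}$ is unstable, we may replace $\cG$ by the kernel of its map to the Harder-Narasimhan quotient of $\cG|_{B_0}$. We call this a \textit{Harder-Narasimhan step}. It is the non-Archimedean counterpart of moving for unit time along the geodesic ray of the filtration.

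When $L_E$ is nef, all $\Fr^{j*} E$ are semistable. Langton's theorem \cite{Lang}, cf. \cite[Theorem 2.B.1]{HL}, then says that the special fiber becomes semistable after finitely many steps. Let $\cG_0$ be obtained in this way from any extension of $E$, and $\cG_{j+1}$ from $\Fr^* \cG_j$. The next result answers Question B) for these ruled surfaces.

\begin{thm}\label{thm_min}
If $L_E$ is nef, then for any model metric $h_0$, the sequence $\Psi(h_0, FS_j(\cG_j))$ is non-increasing and tends to $\inf_{h \in \cH^+(L_E)} \Psi(h_0, h) \in [-\infty, +\infty[$.
\end{thm}

We now turn to $\CC$, where the energy makes sense for real classes as well. If $\theta$ is a smooth closed real $(1,1)$-form on a fibered surface with $\int \theta^2 = 0$, and $\theta_\varphi := \theta + dd^c \varphi$, then up to a positive factor (\ref{eq_energy}) reads
\begin{equation}\label{eq_energy_c}
\Psi(\theta, \varphi) = - \int_X \varphi \cdot (\theta^2 + \theta \wedge \theta_\varphi + \theta_\varphi^2).
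\end{equation}
We call the class $[\theta]$ relatively K\"ahler if some $\theta_\varphi$ is positive on $\ker d\pi$, and we minimize over such $\varphi$.

Let $X_0$ be a projective K3 surface whose Picard lattice $S$ either has rank one or is the hyperbolic plane $U$. In the second case, $X_0$ has an elliptic fibration with a section, whose class we denote by $\sigma$. Fix an ample class $H \in S$. Let $X_\tau$, $\tau \in T$, be the universal deformation in which $S$ remains of type $(1,1)$, over a small ball $T$. Define
\begin{equation}
\cP := \big\{ (\tau, \alpha) : \tau \in T, \ \alpha \in H^{1,1}(X_\tau, \RR), \ \alpha^2 = 0, \ \alpha \cdot H = 1 \big\},
\end{equation}
adding the open condition $\alpha \cdot \sigma > 0$ when $S \simeq U$.

\begin{thm}\label{thm_k3}
For all $(\tau, \alpha)$ in a dense $G_\delta$ subset of $\cP$, the class $\alpha$ is nef and the following holds.

a) No closed positive current in $\alpha$ has a bounded potential.

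b) If $S \simeq U$, then $\alpha$ is relatively K\"ahler for the elliptic fibration of $X_\tau$, and its energy is unbounded from below.
\end{thm}

Part a) has a consequence for Ricci-flat metrics. Let $[\theta] \neq 0$ be a nef class of square zero on a K3 surface, and let $\omega$ be a K\"ahler form. For $\epsilon > 0$, Yau's theorem \cite{Yau} gives a Ricci-flat K\"ahler form $\theta + \epsilon \omega + dd^c \varphi_\epsilon$ with $\sup \varphi_\epsilon = 0$.

\medskip
\noindent\textbf{Conjecture 2.} (Tosatti \cite[\S 3]{Tos}) The functions $\varphi_\epsilon$ are uniformly bounded as $\epsilon \to 0$. In particular, $[\theta]$ contains a closed positive current with bounded potential.
\medskip

Currents with continuous potentials were constructed by Cantat \cite{Can} in the eigenclasses of automorphisms. Filip-Tosatti \cite{FT2} constructed them on the whole boundary of the ample cone, for a class of projective K3 surfaces without $(-2)$-curves. Smooth semipositive representatives need not exist \cite{FT1}.

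\begin{cor}\label{cor_tos}
Conjecture 2 is false. In every degree, there is a dense set of polarized K3 surfaces carrying a nef class of square zero for which $\| \varphi_\epsilon \|_{L^\infty} \to \infty$ as $\epsilon \to 0$.
\end{cor}

\begin{rem}
The classes in Theorem \ref{thm_k3} are irrational, and we do not decide Conjecture 1 for $\QQ$-line bundles in characteristic zero. Theorem \ref{thm_k3} shows that a proof over $\CC$ would have to use the rationality of the class.
\end{rem}

Our method starts from the main idea of \cite{Fin}. One follows the geodesic ray of the Harder-Narasimhan filtration on a high direct image, and then returns to the total space by the Fubini-Study map. In \cite{Fin}, the filtration belongs to the fibration under study, and it is asymptotically trivial when $L$ is nef of volume zero. We take it instead from a \textit{neighboring} fibration on which $L$ is not nef. The energy decreases linearly along its ray, and the ray can be followed for as long as the two fibrations cannot be told apart. A nef fibration which is extremely close to infinitely many non-nef ones thus has unbounded energy.

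This requires nefness to be non-open in families. In characteristic $p$, that phenomenon goes back to Monsky \cite{Mon} and Brenner-Monsky \cite{BM}; see Langer \cite{Lan}. The exceptional parameters in Monsky's family are constants, which form a discrete subset of $F$, so we need a new family. Its construction uses the digits of parabolic weights in base $q$, in the spirit of Han-Monsky \cite{HM}. For real classes, non-openness is due to Lesieutre \cite{Les}. Semicontinuity on the space of pairs $(X, \alpha)$ was used by Sibony-Soldatenkov-Verbitsky \cite{SSV} to prove uniqueness of positive currents. The passage from dense resonances to divergence is the one from Cremer's work \cite{Cre} on linearization.

The paper is organized as follows. In Section \ref{sect_deq}, we compute the energy along Harder-Narasimhan steps and prove Theorem \ref{thm_min}. In Section \ref{sect_family}, we construct the bundles $E_a$ and prove Theorem \ref{thm_main}. These proofs rely on two statements, which are established in Sections \ref{sect_five} and \ref{sect_almost}. Section \ref{sect_k3} treats K3 surfaces.

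\medskip
\textbf{Notations.} We have $0 \in \NN$. In Sections \ref{sect_deq}--\ref{sect_almost}, we keep $k, R, F, B_0, \cB, B$ as above, and $(X, L) = (\PP(E), L_E)$. Two model metrics $h, h'$ are given by $\QQ$-line bundles $\cL, \cL'$ on a common normal projective model $\cX$ of $X$. The difference $V = \cL' - \cL$ is a $\QQ$-Cartier divisor supported on the special fiber $\cX_0$. Up to the positive factor $\log |t|^{-1}$, which we drop, (\ref{eq_energy}) means
\begin{equation}\label{eq_energy_na}
\Psi(h, h') = - V \cdot (\cL^2 + \cL \cdot \cL' + \cL'^2).
\end{equation}
We have $\Psi(h, h'') = \Psi(h, h') + \Psi(h', h'')$. Since $L^2 = 0$, adding a multiple of $\cX_0$ to $V$ does not change (\ref{eq_energy_na}). The uniform distance $d(h, h')$ is the least $c$ with $-c \cX_0 \leq V \leq c \cX_0$. Divisors on $B_0$ are pulled back to $\cB$ without change of notation.

\section{Dequantization of Harder-Narasimhan rays}\label{sect_deq}

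In this section we attach metrics on $L$ to extensions of the Frobenius pull-backs of $E$, and compute their energy. We then prove Theorem \ref{thm_min}, assuming an estimate from Section \ref{sect_almost}.

The $j$-th relative Frobenius $X \to \PP(\Fr^{j*} E)$ is a finite $B$-morphism of degree $q^j$. It pulls $L_{\Fr^{j*} E}$ back to $q^j L$. Let $\cG$ be a vector bundle on $\cB$ extending $\Fr^{j*} E$. The normalization of $\PP(\cG)$ in the function field of $X$ is a model of $X$, finite over $\PP(\cG)$. The pull-back of $q^{-j} L_{\cG}$ to this model is relatively ample over $\cB$, and we denote the corresponding metric by $FS_j(\cG) \in \cH^+(L)$.

The pair $(\PP(\cG), L_\cG)$ does not change when $\cG$ is twisted by a line bundle. So we also allow $\cG$ to extend $\Fr^{j*} E$ only up to such a twist. Using the relative Frobenius of $\PP(\cG)$ over $\cB$, we see that
\begin{equation}\label{eq_level}
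FS_{j+1}(\Fr^* \cG) = FS_j(\cG).
\end{equation}

\begin{lem}\label{lem_step}
Let $M$ be a quotient line bundle of $\cG|_{B_0}$, and let $\cG' := \ker(\cG \to M)$. Then
\begin{equation}
\Psi(FS_j(\cG), FS_j(\cG')) = \frac{\deg M - \frac{1}{2} \deg \cG|_{B_0}}{q^{2j}}, \qquad d(FS_j(\cG), FS_j(\cG')) = \frac{1}{2 q^j}.
\end{equation}
\end{lem}

\begin{proof}
Assume first that $j = 0$. Blow up the curve $C = \PP(M)$ in $\PP(\cG)$. Let $Z$ be the exceptional divisor, and let $\cL$ be the pull-back of $L_\cG$. The image of $\pi^* \cG' \to \cO(1)$ is $\mathcal{I}_C \otimes \cO(1)$, and $\det \cG' = t \cdot \det \cG$. So the blow-up $\cX$ dominates $\PP(\cG')$, and $V = \frac{1}{2} \cX_0 - Z$. As $\cX_0$ is the sum of $Z$ and the strict transform of the special fiber, the distance is $\frac{1}{2}$.

We have $\cL \cdot C = \deg M - \frac{1}{2} \deg \cG|_{B_0}$. The normal bundle of $C$ in $\PP(\cG)$ has the same degree as its normal bundle in the special fiber, namely $2 \, \cL \cdot C$. Hence $Z \cdot \cL^2 = 0$, $Z^2 \cdot \cL = - \cL \cdot C$ and $Z^3 = -2 \, \cL \cdot C$. The energy equals
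\[
Z \cdot (3 \cL^2 - 3 \cL \cdot Z + Z^2) = \cL \cdot C.
\]

For general $j$, we pull back by a map of degree $q^j$ and divide the line bundles by $q^j$. This multiplies the energy by $q^j \cdot q^{-3j}$ and the distance by $q^{-j}$.
\end{proof}

Fix an ample divisor $D$ on $B_0$. For rational $\epsilon > 0$, we call a metric \textit{$\epsilon$-nef} if it is given by a model $\cL$, relatively ample over $\cB$, such that $\cL + \epsilon \pi^* D$ is nef on the special fiber. Then $L + \epsilon \pi^* D$ is nef as well. The following result, proved in Section \ref{sect_almost}, says that such metrics almost minimize the energy.

\begin{thm}\label{thm_almost}
If $h'$ is $\epsilon$-nef, then $\Psi(h', h) \geq - 12 \, \epsilon \cdot \deg D \cdot d(h', h)$ for any $h \in \cH^+(L)$.
\end{thm}

\begin{cor}\label{cor_crit}
Let $h_0$ be a model metric. Suppose that $h_j$, $j \geq 1$, is $\epsilon_j$-nef, and that $\epsilon_j \cdot (1 + d(h_0, h_j)) \to 0$. Then $\Psi(h_0, h_j)$ tends to $\inf_{h \in \cH^+(L)} \Psi(h_0, h)$.
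\end{cor}

\begin{proof}
For any $h \in \cH^+(L)$, Theorem \ref{thm_almost} gives
\[
\Psi(h_0, h) \geq \Psi(h_0, h_j) - 12 \, \epsilon_j \cdot \deg D \cdot \big( d(h_j, h_0) + d(h_0, h) \big).
\]
So $\limsup \Psi(h_0, h_j)$ is at most the infimum. We conclude since $h_j \in \cH^+(L)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_min}]
Put $h_j := FS_j(\cG_j)$. By the cocycle identity, we may take $FS_0(\cG_0)$ as the reference metric. Let $\ell_j$ be the number of Harder-Narasimhan steps leading from $\Fr^* \cG_{j-1}$ to $\cG_j$. At each of them, $\deg M - \frac{1}{2} \deg \cG|_{B_0} \leq - \frac{1}{2}$. By (\ref{eq_level}) and Lemma \ref{lem_step},
\[
\Psi(h_{j-1}, h_j) \leq - \tfrac{1}{2} q^{-2j} \ell_j, \qquad d(h_{j-1}, h_j) \leq \tfrac{1}{2} q^{-j} \ell_j.
\]
This proves monotonicity, and it proves the theorem if $\sum q^{-2j} \ell_j = +\infty$. If the series converges, then $q^{-j} d(h_0, h_j) \leq \sum_{i \leq j} q^{i - j} \cdot q^{-2i} \ell_i$ tends to zero by dominated convergence.

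Let $g_0$ be the genus of $B_0$. Over $\bar{k}$, twist $\cG_j|_{B_0}$ so that its slope lies in $]2g_0 - 1, 2g_0]$. Being semistable, it is then globally generated. Hence $L_{\cG_j} + (2g_0 + 1) \pi^* D$ is nef on the special fiber, and $h_j$ is $(2g_0+1) q^{-j}$-nef. Corollary \ref{cor_crit} now applies.
\end{proof}

\section{Ruled surfaces with a $p$-adic parameter}\label{sect_family}

We now construct the bundles $E_a$ and prove Theorem \ref{thm_main}, postponing one computation to Section \ref{sect_five}. We use bundles described by five lines in a plane, for which the Frobenius pull-back can be followed explicitly.

Fix distinct elements $x_1, \ldots, x_5 \in k$ and an integer $N \geq 1$ prime to $p$, to be specified below. Let $B_0$ be the smooth projective model of the curve $v^N = \prod_i (x - x_i)$. It is geometrically integral. It has a single point $P_i$ over $x_i$, and $x - x_i$ vanishes there to order $N$.

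A \textit{configuration} is a tuple $y = (y_1, \ldots, y_5)$ of lines in $F^2$. We identify $z \in F \cup \{ \infty \}$ with the line through $(1, z)$. A \textit{weight} is a vector $w \in (\frac{1}{N} \NN)^5$, and $e_1, \ldots, e_5$ is the standard basis. For an $R$-lattice $\Lambda \subset F^2$, define
\begin{equation}
\cE(\Lambda, y, w) := \ker \Big( \Lambda \otimes \cO_{\cB} \to \bigoplus_{i = 1}^5 \frac{\Lambda}{\Lambda \cap y_i} \otimes \cO_{N w_i P_i} \Big).
\end{equation}
This is a vector bundle of rank two on $\cB$, of degree $- N \sum w_i$ on the fibers. Its restriction to $B$ does not depend on $\Lambda$. We write $\cE(y, w)$ when $\Lambda = R^2$. Since $\Fr$ is flat,
\begin{equation}\label{eq_frob}
\Fr^* \cE(y, w) = \cE(y^q, q w).
\end{equation}

Let $\Lambda' \subset \Lambda$ be the preimage of a line $\ell \subset \Lambda / t \Lambda$, and let $I$ be the set of indices $i$ for which $y_i$ reduces to $\ell$. Then $\cE(\Lambda', y, w)$ is the kernel of the map from $\cE(\Lambda, y, w)$ to $(\Lambda / \Lambda') \otimes \cO_{B_0}$. The image of this map is $M = \cO_{B_0}(- N \sum_{i \in I} w_i P_i)$. So Lemma \ref{lem_step} applies, with
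\begin{equation}\label{eq_linear}
\deg M - \frac{1}{2} \deg \cE(\Lambda, y, w)|_{B_0} = N \Big( \frac{1}{2} \sum_{i = 1}^5 w_i - \sum_{i \in I} w_i \Big).
\end{equation}

By (\ref{eq_frob}), Frobenius makes the weights grow. We bring them back to $[0, 1]^5$ by Hecke modifications. Suppose that $y_i \neq y_{i'}$, and let $m \geq 1$. Let $A(x)$ be the matrix acting by $(x - x_{i'})^m$ on $y_i$ and by $(x - x_i)^m$ on $y_{i'}$. The \textit{move} $T_{i i'}^m$ fixes $y_i$ and $y_{i'}$, and replaces each other line $y_l$ by $A(x_l)^{-1} y_l$. If $y_i = 0$ and $y_{i'} = \infty$, it reads
\begin{equation}\label{eq_move}
y_l \mapsto \Big( \frac{x_l - x_{i'}}{x_l - x_i} \Big)^m \cdot y_l.
\end{equation}
Moves commute with the action of $GL_2(F)$ and with $y \mapsto y^q$. Note that $T_{i i'}^{q-1}$ is the identity wherever it is defined.

\begin{lem}\label{lem_hecke}
Let $w \in [0, 1]^5$ be a weight, and suppose that $y_i$ and $y_{i'}$ have distinct reductions in $\Lambda / t \Lambda$. Then, up to a twist by a line bundle, $A(x)$ induces an isomorphism
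\[
\cE(\Lambda, T_{i i'}^m y, w) \simeq \cE(\Lambda, y, w + m(e_i + e_{i'})).
\]
\end{lem}

\begin{proof}
By assumption, $\Lambda$ has a basis made of generators of $\Lambda \cap y_i$ and $\Lambda \cap y_{i'}$, and $A(x)$ is diagonal in it. Near $P_i$, it multiplies the first coordinate by a unit and the second by $(x - x_i)^m$. This raises the weight at $P_i$ by $m$, and the same holds at $P_{i'}$.

Away from these two points and from $x = \infty$, the matrix $A(x)$ is invertible. Near each other point $P_l$, it is congruent to $A(x_l)$ modulo $x - x_l$. As $w_l \leq 1$, it matches the two conditions imposed at $P_l$. Finally, $x^{-m} A(x)$ is invertible over $x = \infty$, which accounts for the twist.
\end{proof}

We call a move $T_{i i'}^m$ \textit{integral} if $y_i$ and $y_{i'}$ have distinct reductions in $R^2 / t R^2$. Two configurations are \textit{equivalent} if they differ by an element of $GL_2(R)$. Put $y[z] := (0, \infty, t, 1, z)$. The kernel of $PGL_2(R) \to PGL_2(k)$ is a pro-$p$ group, so its elements can be raised to any power $a \in \ZZ_p$. The following statement is proved in Section \ref{sect_five}.

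\begin{prop}\label{prop_five}
If $q \geq 7$, there are $x_1, \ldots, x_5$, an integer $b \geq 1$ and $\gamma \in PGL_2(R)$, congruent to the identity modulo $t$, with the following properties.

a) For any $z \in \PP^1(F)$, apply $T_{12}^1$ and then $T_{34}^{q-2}$ to $y[z]$, and do this $b$ times. All these moves are integral, and the result is equivalent to $y[\gamma(z)]$.

b) Put $\nu(a) := \ord_t \gamma^a(0)$. There is $\lambda > 0$ such that $\nu(a) - \lambda / |a|_p$ is bounded on $\ZZ_p \setminus \{ 0 \}$.
\end{prop}

We fix these data and put $r := 2b + 1$, $Q := q^r$, $N := Q - 1$. Let $T_0, T_1, \ldots$ be the sequence of moves of period $r$ whose first $r$ terms are
\begin{equation}
T_{15}^{q-1}, \quad T_{12}^1, \ T_{34}^{q-2}, \quad \ldots, \quad T_{12}^1, \ T_{34}^{q-2}.
\end{equation}
The first move changes nothing. Its role is to test whether $y_5 \neq y_1$. If $T_j = T_{i i'}^m$, we put $u_j := m (e_i + e_{i'})$, and we define
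\begin{equation}\label{eq_weights}
w^{(j)} := \sum_{l = 0}^{\infty} q^{-l-1} u_{j + l}, \qquad \text{so that} \qquad q w^{(j)} = u_j + w^{(j+1)}.
\end{equation}
By periodicity, $N w^{(j)}$ is integral. Since $m \leq q - 1$, we have $w^{(j)} \in [0, 1]^5$.

For $a \in \ZZ_p$, put $y^{(0)} := y[\gamma^{-a}(0)]$ and $y^{(j+1)} := T_j y^{(j)}$. By Proposition \ref{prop_five},
\begin{equation}\label{eq_orbit}
y^{(rn)} \text{ is equivalent to } y[\gamma^{n - a}(0)].
\end{equation}
So the sequence $y^{(j)}$ is defined for all $j$ if $a \notin \NN$, and for $j \leq rn$ if $a = n \in \NN$. We set
\begin{equation}
\cE_j := \cE \big( (y^{(j)})^{q^j}, w^{(j)} \big), \qquad E_a := \cE_0|_B.
\end{equation}
Any two distinct lines have distinct reductions for some lattice. Hence (\ref{eq_frob}), (\ref{eq_weights}) and Lemma \ref{lem_hecke} identify $\cE_j|_B$ with $\Fr^{j*} E_a$, up to a twist. We obtain metrics $h_j := FS_j(\cE_j)$ on $L = L_{E_a}$.

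\begin{lem}\label{lem_gain}
Let $a \notin \NN$. If $r$ does not divide $j$, then $h_{j+1} = h_j$. If $j = rn$, then
\begin{equation}
\Psi(h_j, h_{j+1}) = - N \Big( 1 - \frac{1}{q} \Big) \frac{\nu(n - a)}{Q^n}, \qquad d(h_j, h_{j+1}) \leq \nu(n - a).
\end{equation}
\end{lem}

\begin{proof}
In the first case, the move $T_j$ is integral. Lemma \ref{lem_hecke} then identifies $\cE_{j+1}$ with $\Fr^* \cE_j$ over all of $\cB$, up to a twist, and we use (\ref{eq_level}).

Let $j = rn$, and write $y := (y^{(j)})^{q^{j+1}}$, $w := w^{(j+1)}$. As $T_j$ is the identity, $\Fr^* \cE_j = \cE(y, u_j + w)$ and $\cE_{j+1} = \cE(y, w)$. By (\ref{eq_orbit}), we may assume that $y_1 = 0$ and that $y_5$ has valuation $s := q^{j+1} \nu(n - a)$.

Consider the lattices $\Lambda_i := R \oplus t^i R$, $0 \leq i \leq s$. For $i < s$, the lines $y_1$ and $y_5$ have the same reduction in $\Lambda_i / t \Lambda_i$, and its preimage is $\Lambda_{i+1}$. For $i = s$, their reductions are distinct. By Lemma \ref{lem_hecke}, we get the chain
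\begin{equation}\label{eq_chain}
\Fr^* \cE_j = \cE(\Lambda_0, y, u_j + w) \supset \cE(\Lambda_s, y, u_j + w) \simeq \cE(\Lambda_s, y, w) \subset \cE(\Lambda_0, y, w) = \cE_{j+1}.
\end{equation}
Each inclusion consists of $s$ modifications as in Lemma \ref{lem_step}, at level $j + 1$. So $d(h_j, h_{j+1}) \leq s / q^{j+1}$.

The two inclusions involve the same lattices and the same lines, and they are traversed in opposite directions. Since (\ref{eq_linear}) is linear in the weight, the contributions of $w$ cancel. For the weight $u_j = (q-1)(e_1 + e_5)$, each of the $s$ steps has $1, 5 \in I$, and (\ref{eq_linear}) equals $- N (q - 1)$. Therefore $\Psi(h_j, h_{j+1}) = - N (q-1) s / q^{2(j+1)}$, as claimed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Suppose first that $a = n \in \NN$, and let $j = rn$, $w = w^{(j)}$. By (\ref{eq_orbit}), the first and the fifth lines of $y^{(j)}$ coincide, and they differ from the other three. Dividing by this line gives a quotient line bundle of $\cE_j|_B$ of degree $- N (w_1 + w_5)$. By (\ref{eq_weights}),
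\[
w_1 + w_5 - w_2 - w_3 - w_4 \geq \frac{2(q-1)}{q} - \frac{2(q-2)}{q(q-1)} > 0.
\]
So this degree is less than the slope of $\cE_j|_B$. The corresponding section of $\PP(\cE_j|_B)$ has negative degree with respect to $L_{\cE_j}$, and $L$ is not nef.

Suppose now that $a \notin \NN$, and take $D := N \sum P_i$. Since $w^{(j)} \in [0,1]^5$, the bundle $\cE_j(D)|_{B_0}$ contains $\cO_{B_0}^2$, so it is nef. As $\deg \cE_j|_{B_0} \leq 0$, it follows that $L_{\cE_j} + \pi^* D$ is nef on the special fiber. Hence $h_j$ is $q^{-j}$-nef. Letting $j \to \infty$, we see that $L$ is nef, which proves a).

We claim that
\begin{equation}\label{eq_exact}
\inf_{h \in \cH^+(L)} \Psi(h_0, h) = - (Q - 1) \Big( 1 - \frac{1}{q} \Big) \sum_{n = 0}^{\infty} \frac{\nu(n - a)}{Q^n}.
\end{equation}
By Lemma \ref{lem_gain}, the right-hand side is the limit of $\Psi(h_0, h_j)$. This proves the claim if the series diverges. If it converges, then
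\[
q^{-j} d(h_0, h_j) \leq \sum_{rn < j} q^{rn - j} \cdot \frac{\nu(n - a)}{Q^n} \to 0
\]
by dominated convergence, and the claim follows from Corollary \ref{cor_crit}. By Proposition \ref{prop_five}b), the series in (\ref{eq_exact}) converges if and only if (\ref{eq_series}) holds.
\end{proof}

\begin{rem}
The line $y_1$ defines the Harder-Narasimhan filtration of the unstable Frobenius pull-backs of $E_n$, and the lattices $\Lambda_i$ run along its ray. For $a$ close to $n$, the chain (\ref{eq_chain}) follows this ray until $y_5$ separates from $y_1$.
\end{rem}

\section{Dynamics of five points on the projective line}\label{sect_five}

This section contains the proof of Proposition \ref{prop_five}. The two moves have opposite effects on the cross-ratio of the first four points. Their composition therefore acts on the fifth point alone, and we show that this action has infinite order.

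\begin{proof}[Proof of Proposition \ref{prop_five}]
By (\ref{eq_move}), the multipliers of $T_{12}^1$ and $T_{34}^{q-2}$ are
\[
c_l = \frac{x_l - x_2}{x_l - x_1}, \quad l = 3, 4, 5, \qquad \text{and} \qquad f_l = \frac{x_l - x_3}{x_l - x_4}, \quad l = 1, 2, 5.
\]
Put $\kappa := c_3 / c_4 = f_2 / f_1$, $c := c_5 / c_4$ and $f := f_5 / f_2$. As the $x_l$ are distinct, $\kappa \neq 1$ and $f \kappa = f_5 / f_1 \neq 1$. Once $x_1, \ldots, x_4$ are fixed, at most two values of $x_5$ give $c^2 = \kappa$. Since $q \geq 7$, we can choose $x_5$ with $c^2 \neq \kappa$.

For $u \in tR$, the map $\iota_u(z) := (z - u)/(z - 1)$ lies in $PGL_2(R)$. Writing $\sim$ for equivalence, we have
\[
T_{12}^1 \, y[z] \sim (0, \infty, \kappa t, 1, cz) \sim (\kappa t, 1, 0, \infty, \iota_{\kappa t}(cz)).
\]
The move $T_{34}^{q-2}$ takes the last configuration to one equivalent to $(t, 1, 0, \infty, f \iota_{\kappa t}(cz))$. Applying $\iota_t$, we arrive at $y[g(z)]$, where
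\begin{equation}\label{eq_g}
g(z) := \iota_t \big( f \iota_{\kappa t}(cz) \big) = \frac{c(f - t) z + (1 - f \kappa) t}{c(f - 1) z + 1 - f \kappa t}.
\end{equation}
Both moves are integral, and $g \in PGL_2(R)$. Let $b$ be the order of $g$ modulo $t$, and put $\gamma := g^b$. This proves a).

The matrix in (\ref{eq_g}) has
\[
\det = c f (1 - t)(1 - \kappa t), \qquad \operatorname{tr} = c f + 1 - (c + f \kappa) t.
\]
The trace is nonzero, because $c f = -1$ and $c = - f \kappa$ would give $c^2 = \kappa$. The determinant has two simple zeros. So $\operatorname{tr}^2 / \det$ is a non-constant function of $t$, and the ratio of the eigenvalues is not a root of unity. Moreover, $g(0) \neq 0$, as $f \kappa \neq 1$.

Over a finite extension of $F$, there is therefore a M\"obius transformation $\xi$ with $\xi(0) = 1$ and $\xi(\gamma(z)) = \mu \cdot \xi(z)$, where $\mu \neq 1$. As $\gamma$ is the identity modulo $t$, we have $\lambda := \ord_t(\mu - 1) > 0$. By continuity, $\xi(\gamma^a(0)) = \mu^a$ for all $a \in \ZZ_p$. In characteristic $p$, we have $\mu^{p^i} - 1 = (\mu - 1)^{p^i}$, and hence $\ord_t(\mu^a - 1) = \lambda / |a|_p$. Part b) follows, since $\xi$ is bi-Lipschitz for the chordal distance.
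\end{proof}

\section{Almost nef models as almost minimizers}\label{sect_almost}

Here we prove Theorem \ref{thm_almost}, a local inequality of the same kind as the height inequality in \cite{Zh}. Relative positivity enters through the vanishing of cohomology in degree two.

\begin{proof}[Proof of Theorem \ref{thm_almost}]
Realize $h$ and $h'$ by $\cL$ and $\cL'$ on a common normal projective model $\cX$. We may assume that $\cX$ maps to a projective model $\cB'$ of $B$ which dominates $\cB$, and that both $\cL$ and $\cL'$ are relatively nef over $\cB'$. Put $V := \cL - \cL'$, $c := d(h', h) \in \QQ$, and
\[
\cN := \cL + \epsilon \pi^* D, \qquad \cN' := \cL' + \epsilon \pi^* D, \qquad W := c \cX_0 - V \geq 0.
\]
We claim that
\begin{equation}\label{eq_claim}
W \cdot (\cN^2 + \cN \cdot \cN' + \cN'^2) \geq 0.
\end{equation}

By continuity, we may add the same small ample $\QQ$-line bundle to $\cN$ and $\cN'$. So we assume that $\cN'$ is ample and that $\cN$ is relatively ample over $\cB'$. For $l$ large and divisible, Serre vanishing gives $H^1(\cX, l \cN') = 0$. It also gives $H^2(\cX, l \cN) = H^2(\cB', \pi_* \cO(l \cN))$, and this group vanishes since the fibers of $\cB'$ over $R$ are curves.

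As $\cX_0$ is principal, $l \cN' - l W \simeq l \cN$. The restriction sequence then shows that $H^1(lW, l \cN') = 0$, so $\chi(lW, l \cN') \geq 0$. Filter $\cO_{lW}$ by the powers of the ideal of a Cartier multiple of $W$, and apply the asymptotic Riemann-Roch formula to the graded pieces. We get
\[
\chi(lW, l \cN') = \frac{l^3}{2} \int_0^1 W \cdot (\cN' - s W)^2 \, ds + O(l^2) = \frac{l^3}{6} \, W \cdot (\cN^2 + \cN \cdot \cN' + \cN'^2) + O(l^2),
\]
which proves (\ref{eq_claim}).

We return to the original $\cN$ and $\cN'$. On the generic fiber, $(L + \epsilon \pi^* D)^2 = 2 \epsilon \deg D$. Also, $(\pi^* D)^2$ vanishes on vertical divisors. So (\ref{eq_claim}) becomes
\begin{equation}\label{eq_expand}
6 c \epsilon \deg D \geq V \cdot (\cN^2 + \cN \cdot \cN' + \cN'^2) = - \Psi(h', h) + 3 \epsilon \, V \cdot (\cL + \cL') \cdot \pi^* D.
\end{equation}
For each component $Z$ of $\cX_0$, the class $Z \cdot \pi^* D$ is numerically a non-negative combination of curves contracted in $\cB'$. Hence $Z \cdot (\cL + \cL') \cdot \pi^* D \geq 0$. Since $V \geq - c \cX_0$, we obtain $V \cdot (\cL + \cL') \cdot \pi^* D \geq - 2 c \deg D$. Together with (\ref{eq_expand}), this proves the theorem.
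\end{proof}

\section{Nef classes on K3 surfaces and Ricci-flat metrics}\label{sect_k3}

In this last section we work over $\CC$ and prove Theorem \ref{thm_k3} and Corollary \ref{cor_tos}. We first find a ray of linearly decreasing energy in a non-nef class, and then show that such classes are dense in $\cP$.

The destabilizing filtration is now given by the order of vanishing along a curve. The ray we use is a smooth form of the deformation to its normal cone, cf. \cite{RT}.

\begin{lem}\label{lem_ray}
Let $\pi : X \to B$ be a fibered compact K\"ahler surface, and let $\alpha$ be a relatively K\"ahler class with $\alpha^2 = 0$. If $\alpha \cdot C < 0$ for an effective divisor $C$, then the energy of $\alpha$ is unbounded from below.
\end{lem}

\begin{proof}
By the cocycle identity, we may take a reference form $\theta \in \alpha$ which is positive on $\ker d\pi$. Let $\zeta$ be the canonical section of $\cO(C)$. Choose a smooth metric on $\cO(C)$ with curvature $\eta$, and put $\rho := \log |\zeta|^2$, so that $dd^c \rho = [C] - \eta$. For $s \geq 1$, define
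\[
u_s := \log (|\zeta|^2 + e^{-s}), \qquad \chi_s := - \partial_s u_s = \frac{e^{-s}}{|\zeta|^2 + e^{-s}}.
\]
For some K\"ahler form $\omega$ independent of $s$, we have
\begin{equation}\label{eq_ddc}
dd^c u_s = \chi_s (1 - \chi_s) \, d\rho \wedge d^c \rho - (1 - \chi_s) \eta \geq - \omega.
\end{equation}
So for small $c > 0$, all the forms $\theta + c \, dd^c u_s$ are positive on $\ker d\pi$. By (\ref{eq_energy_c}),
\[
- \Psi(\theta, c u_s) = 3 c \int u_s \theta^2 + 3 c^2 \int u_s \, dd^c u_s \wedge \theta + c^3 \int u_s (dd^c u_s)^2.
\]
The first integral is bounded, since $\rho$ is integrable. By (\ref{eq_ddc}), the measures $(dd^c u_s)^2$ have bounded total variation. So the last integral is at least $- K s$, for a constant $K$.

The $1$-form $(1 - \chi_s^2) d^c \rho$ is smooth on $X$. Its differential is $2 \chi_s^2 (1 - \chi_s) \, d\rho \wedge d^c \rho - (1 - \chi_s^2) \eta$. By Stokes' theorem and (\ref{eq_ddc}),
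\[
\frac{d}{ds} \int u_s \, dd^c u_s \wedge \theta = - 2 \int \chi_s \, dd^c u_s \wedge \theta = - \int (1 - \chi_s)^2 \, \eta \wedge \theta,
\]
which tends to $- \alpha \cdot C$ as $s \to \infty$. Hence $\limsup_{s \to \infty} \Psi(\theta, c u_s) / s \leq 3 c^2 \, \alpha \cdot C + K c^3$. This is negative for small $c$.
\end{proof}

We use standard facts about K3 surfaces from \cite{Huy}. Trivialize the family $X_\tau$ smoothly, and put $\Gamma := H^2(X_0, \ZZ)$. Let $\Omega_\tau \in \Gamma \otimes \CC$ be a generator of $H^{2,0}(X_\tau)$ depending holomorphically on $\tau$. By the local Torelli theorem, $T$ is an open subset of the period domain of $S^\perp$. Thus, for real $\beta$, the function $\tau \mapsto \beta \cdot \Omega_\tau$ vanishes identically only if $\beta \in S \otimes \RR$. We take $T$ so small that $H$ remains ample.

\begin{lem}\label{lem_dense}
The pairs $(\tau, \alpha)$ such that $\alpha \cdot C < 0$ for some irreducible curve $C \subset X_\tau$ are dense in $\cP$.
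\end{lem}

\begin{proof}
It suffices to approximate a pair $(\tau_0, \alpha_0)$ with $\alpha_0 \notin S \otimes \RR$. The quadric of isotropic lines of $\Gamma$ has a rational point, so its rational points are dense in its real points. A primitive isotropic $v \in \Gamma$ lies in a hyperbolic plane. The orthogonal complement of this plane is even and unimodular of signature $(2, 18)$, so it contains a vector $\delta$ with $\delta^2 = -2$. All the vectors $\delta + m v$, $m \in \ZZ$, have square $-2$. We can therefore find $\delta_j \in \Gamma$ with
\[
\delta_j^2 = -2, \qquad \delta_j \cdot H > 0, \qquad \beta_j := \frac{\delta_j}{\delta_j \cdot H} \to \alpha_0.
\]

The function $\tau \mapsto \alpha_0 \cdot \Omega_\tau$ vanishes at $\tau_0$, but not identically. By Hurwitz's theorem, there are $\tau_j \to \tau_0$ with $\beta_j \cdot \Omega_{\tau_j} = 0$. Then $\delta_j$ is the class of a line bundle on $X_{\tau_j}$. It is effective by the Riemann-Roch theorem, as $\delta_j^2 = -2$ and $\delta_j \cdot H > 0$.

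Define $\epsilon_j > 0$ by $\beta_j^2 + 2 \epsilon_j + \epsilon_j^2 H^2 = 0$, and put $\alpha_j := (\beta_j + \epsilon_j H) / (1 + \epsilon_j H^2)$. Then $\epsilon_j \to 0$. So the pairs $(\tau_j, \alpha_j)$ lie in $\cP$ for large $j$, and they converge to $(\tau_0, \alpha_0)$. Finally,
\[
(\beta_j + \epsilon_j H) \cdot \beta_j = - \epsilon_j - \epsilon_j^2 H^2 < 0.
\]
Hence $\alpha_j$ is negative on some component of an effective divisor of class $\delta_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_k3}]
The space $\cP$ is a non-empty open subset of a sphere bundle over $T$, so Baire's theorem applies to it. The pairs with $\operatorname{Pic}(X_\tau) = S$ form a dense $G_\delta$ subset $\cP_0$. The K\"ahler cone of a K3 surface consists of the classes in the positive cone which are positive on all $(-2)$-curves \cite[Chapter 8]{Huy}. The lattice $S$ has no vectors of square $-2$ if it has rank one, and only $\pm \sigma$ if $S \simeq U$. Hence $\alpha$ is nef for all $(\tau, \alpha) \in \cP_0$.

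Choose a smooth family of K\"ahler metrics on $X_\tau$, and let $\theta_{\tau, \alpha}$ be the harmonic representative of $\alpha$. It depends continuously on $(\tau, \alpha)$ in the smooth topology.

To prove a), for $m \in \NN$, let $\mathcal{K}_m \subset \cP$ be the set of pairs admitting a $\theta_{\tau, \alpha}$-plurisubharmonic function $\varphi$ with $|\varphi| \leq m$. This set is closed. Indeed, along a convergent sequence of pairs, a subsequence of the functions $\varphi$ has a weak-$*$ limit in $L^\infty$. In local holomorphic charts of the family, the inequality $\theta_{\tau, \alpha} + dd^c \varphi \geq 0$ passes to the limit in the sense of distributions. The limit thus agrees almost everywhere with a function of the required kind.

If $(\tau, \alpha) \in \mathcal{K}_m$, we can restrict $\varphi$ to the normalization of any irreducible curve $C$, and this gives $\alpha \cdot C \geq 0$. By Lemma \ref{lem_dense}, $\mathcal{K}_m$ has empty interior. So a) holds on the dense $G_\delta$ set $\cP_0 \setminus \bigcup_m \mathcal{K}_m$.

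To prove b), let $e$ be the class of a fiber. The corresponding line bundle on $X_0$ is globally generated, with $h^0 = 2$ and no higher cohomology. So for small $T$, the elliptic fibration extends to a holomorphic family $\pi_\tau : X_\tau \to \PP^1$. For a fixed smooth function $\varphi$, the positivity of $\theta_{\tau, \alpha} + dd^c \varphi$ on $\ker d \pi_\tau$ is an open condition on $(\tau, \alpha)$, and $\Psi(\theta_{\tau, \alpha}, \varphi)$ is continuous. Hence the set $\mathcal{U}$ of relatively K\"ahler pairs is open. So is the subset $\mathcal{U}_m \subset \mathcal{U}$ on which the infimum of $\Psi(\theta_{\tau, \alpha}, \cdot)$ is less than $-m$.

If $(\tau, \alpha) \in \cP_0$ and $\alpha$ is not proportional to $e$, then $(\alpha + e)^2 = 2 \alpha \cdot e > 0$ and $(\alpha + e) \cdot \sigma > 0$. So $\alpha + e$ is K\"ahler, and $\alpha$ is relatively K\"ahler. Thus $\mathcal{U}$ is dense in $\cP$. By Lemmas \ref{lem_ray} and \ref{lem_dense}, each $\mathcal{U}_m$ is dense in $\mathcal{U}$. Intersecting the set found for a) with $\bigcap_m \mathcal{U}_m$ finishes the proof.
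\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_tos}]
Surfaces of Picard rank one are dense among the polarized K3 surfaces of any given degree. Apply Theorem \ref{thm_k3}a) near each of them. If $\varphi_\epsilon$ were uniformly bounded along a sequence $\epsilon \to 0$, a weak limit would give a bounded $\theta$-plurisubharmonic function, which is impossible.
\end{proof}

\end{document}
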